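\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{definition}[lemma]{Definition}

\newcommand{\Ad}{\mathbb A}
\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cP}{\mathcal P}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fsp}{\mathfrak{sp}}
\newcommand{\pure}{\mathrm{pure}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Orth}{O}
\DeclareMathOperator{\Un}{U}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Mp}{Mp}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\Hom}{Hom}
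\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\IH}{IH}
\newcommand{\Kthree}{\mathrm{K3}}
\newcommand{\tSO}{\widetilde{\SO}{}^+}
\newcommand{\latt}[1]{{\langle{#1}\rangle}}

\begin{document}

\title{Hodge classes on moduli spaces of polarised symplectic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Noether--Lefschetz cycles are known to span the Hodge classes of an
orthogonal modular variety in the lowest third of the degrees. We pass this
bound for all lattices containing $II_{2,18}$. For the $20$-dimensional moduli
spaces of polarised manifolds of $\Kthree^{[m]}$ type we obtain the
Noether--Lefschetz, Hodge and Tate conjectures in every codimension other than
$9$ and $10$. If $m-1$ is squarefree, only the middle codimension is left out.
We also prove the Hodge conjecture in all codimensions for the moduli spaces
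of polarised $\Kthree$ surfaces with at most three marked points.
\end{abstract}

\section{Special classes}

Consider an even lattice $L$ of signature $(2,n)$ with $n\ge 5$, the quadratic
space $V=L\otimes\QQ$ and the type $IV$ domain $\cD(L)$. An arithmetic group
$\Gamma\subset\Orth^+(V)$ gives the modular variety
$\cF_L(\Gamma)=\Gamma\backslash\cD(L)$. The basic example for us is the group
$\tSO(L)$ of those elements of $\SO^+(L)$ which act trivially on $L^\vee/L$.
We write $\lambda$ for the class of the bundle of modular forms of weight $1$.

A negative definite subspace $M\subset V$ of dimension $r$ determines the
subdomain of points orthogonal to $M$. Its image $Z_M\subset\cF_L(\Gamma)$ has
codimension $r$. On a moduli space the $Z_M$ are the Noether--Lefschetz loci.
Classes of algebraic cycles lie in the lowest weight part
$H^k_\pure=W_kH^k$ of the cohomology.

\begin{definition}
A class in $H^{2r}(\cF_L(\Gamma))$ is {\bf special} if it is a linear
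combination of classes $\lambda^j[Z_M]$ with $j+\dim M=r$. The space of such
classes is denoted by $S^r$.
\end{definition}

Gritsenko and Hulek \cite{GH} deduce the uniruledness of certain modular
varieties from a relation $k\lambda=\sum m_v[Z_v]$ in $S^1$, provided by a
reflective modular form. One would like to know how much of the geometry is
governed by special classes in general, including the many cases of general
type \cite{GHS1,GHS2}. The Noether--Lefschetz problem, a strong form of the
Hodge conjecture, asks whether all Hodge classes are special. The main known
result is due to Bergeron, Li, Millson and M{\oe}glin.

\begin{theorem}[see \cite{BMM,BLMM}]\label{thm-known}
If $r<(n+1)/3$, then all rational classes of type $(r,r)$ in
$H^{2r}(\cF_L(\Gamma))$ are special.
\end{theorem}

For $\Kthree$ surfaces $(n=19)$ and manifolds of $\Kthree^{[m]}$ type $(n=20)$
this means $r\le 6$. According to \cite{BLMM} the bound is expected to be sharp
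when $\Gamma$ is arbitrary. We show that the groups of these moduli problems
behave much better.

Let $U$ be the hyperbolic plane and $II_{2,18}=2U\oplus 2E_8(-1)$. For an even
positive definite lattice $B\neq0$ let $c(B)$ be the greatest common divisor of
the integers $(b,b)/2$, $b\in B$.

\begin{theorem}\label{thm-main}
Let $L=II_{2,18}\oplus B(-1)$ and $n=18+\rank B$, and let $\Gamma$ be an
arithmetic group containing $\tSO(L)$. Then
$$
H^{2r}_\pure(\cF_L(\Gamma))=S^r\qquad\text{for $r\le 8$ and for $r\ge n-9$.}
$$
The same holds for $r=9$ if $n=19$ or if $c(B)$ is squarefree.
\end{theorem}

In \S 2 we detect special classes by a pole of an $L$-function. In \S 3 we
show that the non-tempered part of the relevant Arthur parameters has level
one, whatever the discriminant of $L$ is. This settles $n=19$, also with
coefficients. In \S 4 we raise the dimension by induction. The applications to
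moduli spaces follow in \S 5.

\section{A sufficient criterion for a class to be special}

We use complex coefficients. Torsion in $\Gamma$ is handled by passing to a neat
normal subgroup and taking invariants. Let $G=\SO(V)$, let
$K^0=\SO(2)\times\SO(n)$, and let $\fg=\mathfrak k\oplus\fp$ be the
complexified Cartan decomposition. Let $V_\xi$ be the irreducible representation
of $G$ of highest weight $\xi$. A special class with coefficients in $V_\xi$
is a combination of classes $\lambda^j[Z_M\otimes x]$ with $x\in V_\xi$ fixed
by $\SO(M^\perp)$.

Let $X=\cF_L(\Gamma)$, and let $\IH^k$ denote the intersection cohomology of its
Baily--Borel compactification. We use the following standard facts.
\begin{itemize}
\item The image of $\IH^k\to H^k(X,V_\xi)$ is the lowest weight part
\cite{PS}. The boundary is a curve, so this map is bijective for $k\le n-2$ and
injective for $k=n-1$. The class $\lambda$ satisfies hard Lefschetz on $\IH^*$.
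\item $\IH^k$ is the $L^2$-cohomology \cite{Lo,SS}. For the Shimura variety of
level $K_f$ it is the sum of the spaces
$H^k(\fg,K^0;\pi_\infty\otimes V_\xi)\otimes\pi_f^{K_f}$ over the discrete
automorphic spectrum of $G$ \cite{BC}.
\item Let $r<n/2$ and $\xi_i=0$ for $i>r$. The module $A_r(\xi)$ of \cite{VZ}
with Levi subgroup $\Un(1)^r\times\SO^0(2,n-2r)$ has lowest $K^0$-type
$\mu=\xi+(2^r)$, trivial on $\SO(2)$. Its cohomology starts in degree $2r$ with
the line $\Hom_{K^0}(\Lambda^{2r}\fp\otimes V_\xi^\vee,A_r(\xi))$. Below degree
$n$ it is generated from this line by $\lambda$. For $\xi=0$ these modules
account for all harmonic forms of type $(p,p)$ with $2p<n$.
\end{itemize}

Let $\cP=\CC[z_{\alpha j}]$, $1\le\alpha\le n+2$, $1\le j\le r$, be the Fock
model of the Weil representation of $\Orth(V_\RR)\times\Mp_{2r}(\RR)$. The
indices $\alpha\le n$ belong to $\Orth(n)$. The pluriharmonic polynomials of
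$\Orth(n)$-type $\mu$ in the $z_{\alpha j}$, $\alpha\le n$, form an irreducible
$\Orth(n)\times\GL_r$-module. Let $\Phi_\mu$ be its highest weight vector.
Kudla and Millson \cite{KM}, and Funke and Millson \cite{FM} for $\xi\neq0$,
construct a $K^0$-map
$$
\varphi:\Lambda^{2r}\fp\otimes V_\xi^\vee\to\cP
$$
whose image contains $\Phi_\mu$ (see also \cite{BMM}). They prove that for every
$g\in\Mp_{2r}(\Ad)$ and every Schwartz function $\Phi_f$ on $V(\Ad_f)^r$ the
theta series $\theta(g,\cdot\,;\varphi\otimes\Phi_f)$ is a closed form whose
class is special.

For cuspidal representations the next theorem is the method of \cite{BMM},
which rests on \cite{KR,Mo}. The residual representations in the range of
Theorem \ref{thm-known} are treated in \cite{BLMM}. We need all of the discrete
spectrum.

\begin{theorem}\label{thm-crit}
Let $0<r<n/2$. Let $\pi$ be a discrete automorphic representation of $G$ whose
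archimedean component is $A_r(\xi)$ as a $(\fg,K^0)$-module. Assume that, for all
large finite sets $\Sigma$ of places, the standard $L$-function $L^\Sigma(s,\pi)$
has a pole at $s=n/2-r+1$. Then the classes in $H^{2r}(X,V_\xi)$ defined by
$\pi$ are special.
\end{theorem}

\begin{proof}
Fix a pure tensor $\phi=\phi_\infty\otimes\phi_f\in\pi$. Put
$s_0=(n+1)/2-r\ge1$. Let $E(h,f_s)$ be the Siegel Eisenstein series of
$G^\square=\SO(V\oplus V(-1))\supset G\times G$, with unitary normalisation.
The group $G\times1$ has a simply transitive open orbit on the variety of
Lagrangian subspaces. It consists of those which meet $V\oplus0$ trivially.

Take $\Sigma$ large, containing at least one prime. Let $f_{p,s}$ be spherical
for $p\notin\Sigma$. For a prime $p\in\Sigma$ let $f_{p,s}$ be supported on the
open orbit, and equal there to the normalised characteristic function of a
compact open subgroup of $G(\QQ_p)$ which fixes $\phi$. The section
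$f_{\infty,s}$ is any standard section, finite under a maximal compact subgroup.

\smallskip\noindent{\it Step 1: growth.}
Fix an isotropic flag $X_1\subset X_2\subset V$. Let $h_1$ run through a Siegel
set of $G$, with torus coordinates $t_1\gg t_2\gg1$, and let $h_2$ run through a
compact set. We claim that for every $\epsilon>0$
\begin{equation}\label{eq-growth}
|E((h_1,h_2),f_s)|\ll t_1^{\epsilon}\,(t_1t_2)^{(n+1)/2-\re s},
\end{equation}
locally uniformly in $s$ away from the poles.

Let $Q_j\subset G^\square$ be the stabiliser of $X_j\oplus0$. The constant term of
$E$ along $Q_j$ is a sum over the $Q_j$-orbits of Lagrangians $Y$, indexed by
$\dim(Y\cap X_j)$. By the support condition, the terms with $Y\cap X_j\neq0$
vanish on $G\times G$. The remaining term transforms under $\GL(X_j)$ by
$|\det|^{(n+1)/2-s}$. The difference between $E$ and its constant term along
$Q_1$, respectively $Q_2$, decreases rapidly in $t_1/t_2$, respectively $t_2$
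\cite[I.2]{MW}. For a small $\delta>0$ we use $Q_1$ where $t_2\le t_1^\delta$ and
$Q_2$ elsewhere. This proves (\ref{eq-growth}). The same bound holds for
derivatives in $h_2$.

Since $\phi$ is square integrable,
$|\phi(h_1)|\ll t_1^{n/2-\kappa}t_2^{n/2-1}$ for some $0<\kappa<1$
\cite[I.4]{MW}. So the integral of $E\phi$ over $h_1$ is dominated by
$$
\int_{t_1\gg t_2\gg1}t_1^{1/2-\re s-\kappa+\epsilon}\,t_2^{3/2-\re s}\,
d^\times t_1\,d^\times t_2 .
$$
This converges for $\re s>1-\kappa/2$, a half plane which contains $s_0$.

\smallskip\noindent{\it Step 2: doubling.}
Only the open orbit contributes to $E$ on $G\times G$. Unfolding as in
\cite{PSR} gives
\begin{equation}\label{eq-doub}
\int_{G(\QQ)\backslash G(\Ad)}E((h_1,\cdot\,),f_s)\,\phi(h_1)\,dh_1=
\frac{L^\Sigma(s+\frac12,\pi)}{d^\Sigma(s)}\;
Z_\infty(s,f_\infty)\phi_\infty\otimes\phi_f .
\end{equation}
Here $d^\Sigma(s)=\prod_{1\le j\le (n+2)/2}\zeta^\Sigma(2s+n+3-2j)$ is finite and
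non-zero at $s_0$. The identity holds for large $\re s$, and hence near $s_0$ by
Step 1. The archimedean integral $Z_\infty$ is meromorphic, and for a suitable
$f_\infty$ it has no zero at $s_0$ \cite{LR}. Since $E$ has at most a simple pole
at $s_0$, the residue of (\ref{eq-doub}) is then a non-zero vector of
$\pi_\infty\otimes\phi_f$.

\smallskip\noindent{\it Step 3: the Siegel--Weil formula.}
We use the first term identity \cite{Mo,JS2,GQT}. The sign characters which
occur in it for the full orthogonal group are trivial on $G^\square$. It says
that the residue map at $s_0$ is the tensor product of the local surjections
onto the $\Sp_{2r}$-coinvariants of the Weil representations, followed by a
regularised theta integral. Thus there is a function $\Psi_f$ on
$(V\oplus V(-1))(\Ad_f)^r$, into which we absorb the regularising Hecke operator,
such that the residues $\Res_{s_0}E(h,f_s)$, for varying $f_\infty$, are exactly
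the convergent integrals
$$
I(h;\Psi_\infty)=\int_{\Sp_{2r}(\QQ)\backslash\Sp_{2r}(\Ad)}
\theta(g,h;\Psi_\infty\otimes\Psi_f)\,dg,
\qquad \Psi_\infty\in\overline\cP\otimes\cP .
$$
By Step 2 the formula
$T(\Psi_\infty)=\int I((h_1,\cdot\,);\Psi_\infty)\phi(h_1)\,dh_1$ defines a
non-zero map $T:\overline\cP\otimes\cP\to\pi_\infty\otimes\phi_f$. It is
invariant under $\fsp_{2r}$, and $(\fg,K^0)$-equivariant in the second variable.

\smallskip\noindent{\it Step 4: $K$-types.}
We claim that a non-zero $(\fg,K^0)$-map $\cP\to A_r(\xi)$ is non-zero on
$\Un(\fsp_{2r})\Phi_\mu$. By Frobenius reciprocity we may assume that the map is
equivariant for $\Orth(n)\times\Orth(2)$, for some extension of $A_r(\xi)$ to this
group. As $r<n/2$, the lowest type of this extension is $\mu\otimes1$ or
$\mu\otimes\det$. Its degree in $\cP$ is at most $|\mu|+2$. All other types of
$A_r(\xi)$ have degree at least $|\mu|+2$, because their highest weights arise from
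$\mu$ by adding non-compact positive roots. A type of minimal degree occurs in
the joint harmonics \cite{Ho}. This excludes $\mu\otimes\det$, since $\mu$ already
has $r$ rows. Finally the $\mu\otimes1$-isotypic part of $\cP$ is generated under
$\fsp_{2r}$ by its pluriharmonic polynomials \cite{Ho}. The claim follows.

By invariance we can move $\Un(\fsp_{2r})$ to the first variable. Hence
$T(\Phi'\otimes\Phi_\mu)\neq0$ for some $\Phi'$, and $T(\Phi'\otimes\varphi)$ spans
$H^{2r}(\fg,K^0;\pi_\infty\otimes V_\xi)\otimes\phi_f$. This form is obtained from
the closed forms $\theta(g,\cdot\,;\varphi\otimes\Phi_f)$ by integrating over $g$
and then over $h_1$. Both integrals converge locally uniformly, so they commute
with integration over compact cycles. Therefore its class is special.
\end{proof}

\section{Arthur parameters and unimodular sublattices}

{\bf 3.1 The local statement.}
\smallskip

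Let $\Lambda=mU\otimes\ZZ_p$, let $v$ be an anisotropic vector, and put
$H=\SO(\Lambda)$ and $G=\SO(\Lambda_{\QQ_p}\oplus\QQ_pv)$. We write $\nu=|\det|$,
and $S_a$ for the $a$-dimensional representation of $\SL_2$. A local Arthur
parameter of $G$ has the form
$\psi=\bigoplus_i\rho_i\otimes S_{a_i}\otimes S_{b_i}$ with $\rho_i$ unitary
supercuspidal, where the last factor belongs to Arthur's $\SL_2$.

\begin{proposition}\label{pr-local}
Let $\pi$ be a member of the packet of $\psi$ with a non-zero vector fixed by
$H(\ZZ_p)$. If $b_i\ge2$, then $a_i=1$ and $\rho_i$ is an unramified character.
\end{proposition}

For $\SO(5)$ such vectors are the paramodular ones. In that case closely related
results are in \cite{RS,Sch}, and we borrow the use of the mirabolic group from
\cite{RS}.

\begin{proof}
By a {\it word} of $\pi$ we mean an irreducible constituent
$y_1\otimes\dots\otimes y_l\otimes\sigma_0$ of a cuspidal normalised Jacquet module.
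Each letter is $y=\rho\nu^x$ with $\rho$ unitary, and we call $x\in\RR$ its
exponent. We first show:

\smallskip\noindent
$(*)$ {\it $\pi$ has a word which consists of unramified characters with
non-decreasing exponents $\le-1/2$, then letters with non-increasing exponents
$\ge0$, and then a generic $\sigma_0$.}
\smallskip

The restriction of $\pi$ to $H$ has an irreducible unramified subquotient. It
embeds in an antidominant principal series. We may conjugate it by an element of
$G$ which induces the outer automorphism of $H$. Hence the Jacquet module of
$\pi|_H$ has an unramified subquotient $\chi_1\otimes\dots\otimes\chi_m$ with
exponents $x_1\le\dots\le x_m\le0$.

Let $Z$ be the unipotent radical of the Siegel parabolic of $H$. The quotient of
the Siegel parabolic of $G$ by $Z$ is the mirabolic group
$\GL_m\ltimes\QQ_p^m$. It acts on $E=\pi_Z\otimes\nu^{-(m-1)/2}$. By \cite{BZ},
$E|_{\GL_m}$ has a finite filtration whose quotients are parabolically induced from
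$\nu^{1/2}E^{(m+1-k)}\otimes W_{m-k}$, $0\le k\le m$. Here $E^{(j)}$ is the $j$-th
derivative and $W_{m-k}$ is the Gelfand--Graev representation. By the geometric
lemma there are indices $i_1<\dots<i_k$ such that
$$
\chi=\chi_{i_1}\nu^{-1/2}\otimes\dots\otimes\chi_{i_k}\nu^{-1/2}
$$
occurs in the Jacquet module of $E^{(m+1-k)}$. That module is obtained from $\pi$
by taking the Jacquet module for $\GL_1^k\times\SO(2m-2k+1)$ and then Whittaker
coinvariants on the last factor. The normalisations agree, since
$\frac{m-1}2+\frac{m+2-2i}2=m-i+\frac12$. So $\chi\otimes\sigma$ occurs in a Jacquet
module of $\pi$ for some irreducible generic $\sigma$.

Embed $\sigma$ in a representation induced from cuspidal data. If the exponent is
negative on a simple root, apply the corresponding rank one intertwining
operator. Its kernel is zero or is induced from a non-generic Langlands
constituent \cite{CS}, so $\sigma$ survives. After finitely many steps the exponent
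is dominant. This proves $(*)$.

Let $k(y)$ be the largest number of copies of $y$ with which a word of $\pi$ can
begin. Put $l_i=(a_i-b_i)/2$ and $u_i=(a_i+b_i)/2-1$. We need two properties of the
packet, both due to M{\oe}glin. The first is
\begin{equation}\label{eq-jac}
k(\rho\nu^x)\le\#\{i\mid\rho_i\cong\rho,\ l_i=x\}
\end{equation}
(see \cite[Proposition 8.3]{Xu}). The second is that the extended cuspidal support
of $\pi$ is given by the restriction of $\psi$ to the diagonal $\SL_2$ (see
\cite[Proposition 2.3]{At}). Both pass from parameters of good parity to all
parameters, because the remaining summands enter only through induction of Speh
representations.

Fix $\rho$ and $C>0$. Let $\alpha(C)$ and $\beta(C)$ be the numbers of letters
$\rho^\vee\nu^{-C}$ and $\rho\nu^C$ in the word $(*)$. The parameter of a generic
supercuspidal representation is trivial on $\SL_2$ \cite{JS1}. So the second
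property and the Clebsch--Gordan rule give
\begin{multline}\label{eq-supp}
\alpha(C)-\alpha(C+1)+\beta(C)-\beta(C+1)\\
=\#\{i\mid\rho_i\cong\rho,\ C\in\{|l_i|,|l_i|+1,\dots,u_i\}\}.
\end{multline}

Now let $\tau$ be an irreducible representation of a general linear group. Suppose
that its support contains $y$ exactly $t$ times, one of $y\nu^{\pm1}$ exactly $t'$
times, and the other not at all. Then $\tau$ has a word beginning with at least
$t-t'$ copies of $y$. Indeed, any multisegment with this support contains at least
$t-t'$ singletons $\{y\}$. They can be placed first in the Zelevinsky ordering if
$y\nu$ is absent, and in the Langlands ordering if $y\nu^{-1}$ is absent. We apply
this to initial parts of $(*)$, using the transitivity of Jacquet functors. We get
$$
k(\rho^\vee\nu^{-C})\ge\alpha(C)-\alpha(C+1),\qquad
k(\rho\nu^C)\ge\beta(C)-\beta(C+1).
$$
The first inequality always holds. The second holds if $C>1/2$ or if $\rho$ is not
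an unramified character.

Let $C>1/2$. By (\ref{eq-jac}) and the self-duality of $\psi$, the left side of
(\ref{eq-supp}) is at most $\#\{i\mid\rho_i\cong\rho,\ |l_i|=C\}$. If
$a_i,b_i\ge2$, then $u_i>|l_i|$ and $u_i\ge1$, so $C=u_i$ gives a contradiction.

If $\rho$ is not an unramified character, then $\alpha=0$. For every $C>0$ the left
side of (\ref{eq-supp}) is then at most $\#\{i\mid\rho_i\cong\rho,\ l_i=C\}$. A
summand with $\rho_i\cong\rho$, $a_i=1$ and $b_i\ge2$ gives a contradiction for
$C=-l_i$.
\end{proof}

\noindent{\bf 3.2 Global parameters.}
\smallskip

Let $\Lambda$ be $II_{2,18}$ or $2E_8(-1)$, let $\rank B\le2$, and let $G$ be the
special orthogonal group of $(\Lambda\oplus B(-1))\otimes\QQ$. It is quasi-split at
all primes and has discrete series at infinity. So Arthur's classification
\cite{Ar} applies, in the form proved by Ta\"{\i}bi \cite{Ta}, to its discrete
representations $\pi$ with regular algebraic infinitesimal character. The
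hypotheses left open in \cite{Ar} are supplied by \cite{AGIKMS,HD}.

Thus $\pi$ has a parameter $\psi=\boxplus_i\tau_i[b_i]$ with $\tau_i$ self-dual
cuspidal, and each $\pi_v$ lies in the packet of $\psi_v$. The $\tau_i$ are regular
algebraic up to twist, hence tempered \cite{Ca}. For odd orthogonal $G$ the
representation $\tau_i$ is symplectic exactly when $b_i$ is odd. For even
orthogonal $G$ it is symplectic exactly when $b_i$ is even. We have
\begin{equation}\label{eq-L}
L^\Sigma(s,\pi)=\prod_i\ \prod_{j=1}^{b_i}
L^\Sigma\bigl(s+\tfrac{b_i+1}2-j,\tau_i\bigr).
\end{equation}

Number the entries of the infinitesimal character in decreasing order. Each block
$\tau_i[b_i]$ occupies a set of positions, which splits into strings. The positions
correspond to the definite planes of a compact maximal torus. For $\SO(2,19)$ the
packet of $\psi_\infty$ has one member for each string, obtained by putting the
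positive plane there. Its cohomology starts in degree $20-b$ and has the parity of
$b$, where $\tau[b]$ is the block containing the string. For the block $1[20-2r]$
this member is $A_r(\xi)$.

Suppose that $\tau_i$ is symplectic and of level one. The element of the centraliser
of $\psi$ which is $-1$ on this block then lies in the identity component of the
centraliser of every $\psi_p$. The multiplicity formula therefore requires
\begin{equation}\label{eq-sign}
(-1)^{e_i}=\prod_{j\neq i}\varepsilon(\tfrac12,\tau_i\times\tau_j)^{\min(b_i,b_j)}.
\end{equation}
Here $e_i$ is the number of positions of the block at which the sign of the plane
differs from that of a generic discrete series representation. For the latter the
signs alternate, and for $\SO(2,19)$ the positive planes are those in even
positions. The factors with $\tau_j$ symplectic are $1$. The multiplicity formula is
used in a similar way in \cite{HM} to construct holomorphic forms.

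By Chenevier and Lannes \cite[Theorem F]{CL}, the self-dual algebraic cuspidal
representations of level one and motivic weight $w\le20$ are
$$
1,\quad\Delta_{11},\quad\Delta_{15},\quad\Delta_{17},\quad\Delta_{19},\quad
\Delta_{19,7}.
$$
Here $\Delta_w$ belongs to the elliptic cusp form of weight $w+1$, and
$\Delta_{19,7}$ has infinitesimal character $(\pm\frac{19}2,\pm\frac72)$. All but
the first are symplectic. Proposition \ref{pr-local} gives the following.

\begin{corollary}\label{cor-level}
If $\rank B=1$ and $\pi$ has a non-zero vector fixed by
$\SO(\Lambda)(\widehat\ZZ)$, then every $\tau_i$ with $b_i\ge2$ has level one.
\end{corollary}

We shall use two non-vanishing statements. First, $L^\Sigma(x,\tau)\neq0$ for real
$x\ge1$, by Jacquet and Shalika. Second,
\begin{equation}\label{eq-pos}
L^\Sigma(x,\Delta_w)\neq0\qquad
\text{for $w=11,15$ and $x\in\tfrac12+\ZZ$, $x>-w/2$.}
\end{equation}
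This holds because the cusp forms $\Delta$ and $E_4\Delta$ are positive on the
imaginary axis, so that their Mellin transforms are positive.
\medskip

\noindent{\bf 3.3 Dimension $19$.}

\begin{theorem}\label{thm-19}
Let $L=II_{2,18}\oplus\latt{-2d}$ and $X=\cF_L(\tSO(L))$. Let $k$ be even and
$k'=\min(k,38-k)$. If $k'+2|\xi|\le24$, then $H^k_\pure(X,V_\xi)$ is spanned by
special classes with $\dim M\le k'/2$.
\end{theorem}

\begin{proof}
By hard Lefschetz we may assume $k\le18$. Let $\pi$ contribute in degree $k$.
Corollary \ref{cor-level} applies to it. The entries of its infinitesimal character
are $\xi_i+\frac{21}2-i$. Suppose that $\tau\neq1$ has level one and motivic weight
$w$, and that the highest string of a block $\tau[b]$ starts in position $i$. Then
$\xi$ has a constant value $c$ on this string, and
\begin{equation}\label{eq-w}
w=2c+22-2i-b,\qquad |\xi|\ge c\,(i+b-1).
\end{equation}
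If $b$ is even, then $\tau$ is orthogonal, so $w\ge22$. This gives $c\ge1+b/2$ and
\begin{equation}\label{eq-even}
|\xi|\ge b\,(1+b/2)\ge4 .
\end{equation}

Let $\tau_0[e]$ be the block containing the positive plane. Then $e$ is even and
$k\ge20-e$, so $|\xi|\le2+e/2$. By (\ref{eq-even}) we have $\tau_0=1$. Hence
$\pi_\infty=A_r(\xi)$ with $e=20-2r$. The case $r=0$ gives the powers of $\lambda$.
For $r>0$ it suffices, by Theorem \ref{thm-crit}, to show that (\ref{eq-L}) has a
pole at $s=(e+1)/2$. The block $1[e]$ gives a pole. Blocks with $b\le e$ give no zero,
since their arguments are at least $1$.

Let $\tau[b]$ be a block with $b>e$. Then $\tau$ has level one, and $\tau\neq1$ by
regularity. If $c\ge1$, then $e+1\le b\le|\xi|\le2+e/2$. This forces $e=2$, $b=3$,
$i=1$ and $w=19$. If $c=0$, then $w\le17$, with equality only for $e=2$, $b=3$, $i=1$.
The representations $\Delta_{11}$ and $\Delta_{15}$ give no zero by (\ref{eq-pos}).

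It remains to exclude $e=2$ together with one of the blocks $\Delta_{17}[3]$,
$\Delta_{19}[3]$, $\Delta_{19,7}[3]$. The first two occupy the positions $1,2,3$, and
the last one occupies $1,2,3,6,7,8$. All these planes are negative, so the left side of
(\ref{eq-sign}) is $-1$. Since $|\xi|\le3$, by (\ref{eq-even}) the only block with
$\tau_j$ orthogonal is $1[2]$. So the right side is
$\varepsilon(\frac12,\tau)^2=1$, a contradiction.
\end{proof}

\noindent{\bf 3.4 A definite group.}
\smallskip

The next result will control the boundary in dimension $20$.

\begin{proposition}\label{pr-def}
Let $\Lambda=2E_8(-1)$ and $\rank B=2$. Let $\pi'$ be an automorphic representation of
the corresponding definite group $G'=\SO(18)$. Assume that $\pi'_\infty$ has highest
weight $(2,\dots,2,\pm2)$ and that $\pi'$ has a non-zero vector fixed by
$\SO(\Lambda)(\widehat\ZZ)$. Then $L^\Sigma(s,\pi')$ has no zero at $s=2$.
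\end{proposition}

\begin{proof}
The infinitesimal character is $(10,9,\dots,3,\pm2)$. Blocks with $b\le2$ give no zero.
We show that a block $\tau[b]$ with $b\ge3$ has $\tau=\Delta_{11}$ or $\Delta_{15}$.
Then (\ref{eq-pos}) finishes the proof.

Let $\phi$ be a fixed vector, let $K'\supset\SO(\Lambda)(\widehat\ZZ)$ be a compact open
subgroup fixing it, and let $\phi(g)\neq0$. Take $v\in B$ primitive and of large norm.
A definite lattice of rank $18$ satisfies the local--global principle for primitive
representations of large integers with congruence conditions \cite{HKK}. So $g_fK'v$
contains a rational vector. By Witt's theorem
$g\in G'(\QQ)H'(\Ad)G'(\RR)K'$, where $H'=\SO(v^\perp)$. Hence a real translate of
$\phi$ has non-zero restriction to $H'(\Ad)$.

We obtain an automorphic representation $\sigma$ of $H'$ which is a quotient of
$\pi'|_{H'}$ and has a vector fixed by $\SO(\Lambda)(\widehat\ZZ)$. By interlacing, its
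infinitesimal character is $(\frac{19}2,\dots,\frac52)$. By Corollary \ref{cor-level},
its blocks of length greater than $1$ have odd length and come from $\Delta_{11}$,
$\Delta_{15}$, $\Delta_{17}$.

Let $p$ be an unramified prime and let $\alpha$ be one of the unramified characters
making up $\tau_p$. Assume that $\tau$ is symplectic or that $\alpha^2\neq1$. Then
$\pi'_p$ is a subquotient of a representation induced from $\alpha\circ\det$ on a Levi
factor $\GL_b$. The group $H'$ has at most two orbits on the isotropic $b$-planes,
according to whether they lie in $v^\perp$ or not. The corresponding pieces of the
restriction to $H'$ are parabolically induced from $(\alpha\circ\det)\nu^{1/2}$ on
$\GL_b$ and from $\alpha\circ\det$ on $\GL_{b-1}$, tensored with smooth representations
of the orthogonal factors. In either case $\alpha\nu^{(b-2)/2}$ occurs in the Satake
parameter of $\sigma_p$.

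Suppose that $b$ is odd. Then $\tau$ has even dimension, since $0$ does not occur in the
infinitesimal character. Its Galois representation has distinct Hodge--Tate weights,
so by Chebotarev's theorem $\alpha^2\neq1$ for some $p$ and $\alpha$. This is
impossible, because the exponents of $\sigma_p$ are integers.

So $b$ is even, and for almost all $p$ each Satake eigenvalue of $\tau$ is one of
$\Delta_{11}$, $\Delta_{15}$ or $\Delta_{17}$. Twist the four semisimple Galois
representations to the same weight. The inclusion of eigenvalues persists on the
Zariski closure of their joint image. The kernel of the projection to the last three
acts unipotently, and hence trivially, on the first. The image of this projection is
the connected group of triples in $\GL_2^3$ with equal determinants \cite{Ri}. By
comparing weights we see that the representation of $\tau$ is a sum of copies of the
three standard ones. Since $\tau$ is cuspidal, it equals $\Delta_{11}$, $\Delta_{15}$
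or $\Delta_{17}$.

In the last case $b=4$, and the block has the entries $10,9,8,7$. The left side of
(\ref{eq-sign}) is $+1$. Every block with $\tau_j$ orthogonal has $b_j=1$, dimension
$2k_j$ and entries among $6,\dots,2$. The other blocks occupy an even number of these
five positions, so $\sum k_j$ is odd. The archimedean root number of
$\Delta_{17}\times\tau_j$ is $(i^{36})^{k_j}=1$. At a prime $p$ the root number is the
value at $-1$ of the central character of $\tau_{j,p}$. The product of these values is
$(-1)^{k_j}$. So the right side of (\ref{eq-sign}) is $-1$, a contradiction.
\end{proof}

\section{From divisors to the ambient variety}

The two lemmas of this section hold for every $X=\cF_L(\Gamma)$. The first one plays
the role of the relation given by a reflective form in \cite{GH}, with the advantage
that the divisors can be prescribed. Similar limit arguments appear in \cite{BM,Zu}.

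\begin{lemma}\label{lem-span}
The class $\lambda$ lies in the span of any infinite set of distinct divisors $Z_v$.
\end{lemma}

\begin{proof}
The group $\SO^0(2,n-1)$ is a maximal connected subgroup of $\SO^0(2,n)$ and lies in no
proper parabolic subgroup. So a sequence of distinct $Z_v$ is equidistributed in
$\Gamma\backslash G(\RR)^0$ \cite{MS,CU}. Divided by their volumes, the currents $[Z_v]$
converge to a non-zero invariant form, that is, to a multiple of $\lambda$. Their classes
converge as well, and subspaces of the finite-dimensional space $H^2(X)$ are closed.
\end{proof}

The second lemma allows us to divide by $\lambda$. The idea that Kudla--Millson lifts of
cusp forms are primitive is taken from Bruinier and Zuffetti \cite{BrZ}.

\begin{lemma}\label{lem-div}
Let $n\ge2r+2$ and $\gamma\in H^{2r}(X)=\IH^{2r}$. Assume that
$\lambda\gamma\in S^{r+1}$. Then there are $\gamma_0\in S^r$ and a primitive class
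$\eta\in\IH^{2r+2}$ such that $\lambda(\gamma-\gamma_0)-\eta$ vanishes on $X$. If
$n\ge2r+3$, then $\gamma$ is special.
\end{lemma}

\begin{proof}
Put $g=r+1$. We may pass to deeper levels and average at the end. By \cite{KM} the class
of $\theta(\varphi\otimes\Phi_f)$ is a holomorphic Siegel modular form of genus $g$ and
weight $n/2+1$. Its Fourier coefficient at $T$ is, up to sign, $\lambda^{g-\rank T}$ times
the sum of the cycles defined by the tuples $x\in V^g$ with $-\frac12(x,x)=T$, weighted by
$\Phi_f(x)$. These coefficients span $S^g$. To see this, let $x$ be a basis of $M$ and let
$K$ be a small compact open subgroup of $\Spin(V)(\Ad_f)$. Choose $\Phi_f$ to cut out the
orbit $Kx$ among the tuples with the same Gram matrix. By strong approximation for
$\Spin(M^\perp)$, the rational points of $Kx$ form one orbit of $\Spin(V)(\QQ)\cap K$. So
the coefficient is the single cycle $Z_M$.

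Modulo $\lambda S^r$, these modular forms have no singular coefficients at any cusp. They
are then cusp forms, and we can expand them in an orthonormal basis. Hence $S^g$ is spanned
by $\lambda S^r$ and the classes of the Petersson products $\theta(f)$ of the theta series
with holomorphic cusp forms $f$.

The form $\theta(f)$ is primitive at every point. Indeed $\varphi$ is a multiple of
$\bigwedge_j\zeta_j\wedge\zeta'_j$, where $\zeta_j=\sum_{\alpha\le n}z_{\alpha j}\omega_\alpha$
and $\zeta'_j=\sum_{\alpha\le n}z_{\alpha j}\bar\omega_\alpha$ for a unitary coframe
$\omega_\alpha$. Every term of its contraction with the K\"ahler form has a factor
$\sum_{\alpha\le n}z_{\alpha j}z_{\alpha k}$. On polynomials in these variables,
multiplication by this factor is a raising operator of $\fsp_{2g}$. The image of a raising
operator is orthogonal to $f$.

The form $\theta(f)$ is also square integrable. Write $V=jU\oplus V_j$ for $j=1,2$. By
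Rallis's tower formula \cite{Ra}, the constant term of $\theta(f)$ along the stabiliser of an
isotropic $j$-plane is $|\det|^g$ times a theta lift of $f$ to $\Orth(V_j)$. If this lift is
non-zero, then the lowest $K$-type of $f$ corresponds in the joint harmonics to the type
$(2^g)$ of $\Orth(n-j)$. This requires $2g\le n-j$. So the possible cuspidal exponents are
$g-n/2$ with $2g\le n-1$, and $(g-n/2,\,g+1-n/2)$ with $2g\le n-2$. They satisfy Langlands's
criterion \cite[I.4.11]{MW}.

Thus $\theta(f)$ defines a primitive class in $\IH^{2g}$, which proves the first assertion. If
$n\ge2r+3$, then $\IH^{2g}$ injects into $H^{2g}(X)$. So $\lambda(\gamma-\gamma_0)=\eta$, and the
Lefschetz decomposition gives $\gamma=\gamma_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-main}]
Push-forward along a finite map reduces us to $\Gamma=\tSO(L)$. We use induction on $n$. The
case $n=19$ is Theorem \ref{thm-19} with $\xi=0$. Let $n\ge20$.

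Choose primitive vectors $v\in B$ of unbounded norm. If $n\ge21$ and $c(B)$ is squarefree, we
make this choice as follows. A primitive positive form of rank at least $2$ represents
infinitely many primes, so there is $b_0\in B$ with $(b_0,b_0)/2$ squarefree. We take all $v$
orthogonal to $b_0$. Then $c(B\cap v^\perp)$ is squarefree too.

Let $i_v:Y_v\to X$ be the finite map from the modular variety of the group $\tSO$ of the lattice
$II_{2,18}\oplus(B\cap v^\perp)(-1)$. By Lemma \ref{lem-span} there are finitely many constants
$c_v$ such that
\begin{equation}\label{eq-lef}
\lambda\gamma=\sum_v c_v\,i_{v*}i_v^*\gamma\qquad\text{for all }\gamma\in H^*(X).
\end{equation}
The maps $i_v^*$ preserve pure classes, and the maps $i_{v*}$ preserve special classes.

Let $r\le9$. By hard Lefschetz a pure class of degree $2n-2r$ has the form $\lambda\gamma$ with
$\gamma$ pure of degree $2(n-1)-2r$. It is special by (\ref{eq-lef}) and induction. This proves
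the theorem in codimension at least $n-9$.

Now let $\gamma\in H^{2r}(X)$, where $r\le8$, or $r=9$ and $c(B)$ is squarefree. By
(\ref{eq-lef}) and induction $\lambda\gamma$ is special. By Lemma \ref{lem-div} so is $\gamma$,
unless $n=20$ and $r=9$.

We treat this last case. For $\beta\in\IH^{18}$ let $\partial\beta$ be the collection of its
germs at general points of the one-dimensional cusps. Equivalently, $\partial\beta$ is the
restriction of $\beta$ to the nilmanifolds attached to these cusps. A multiple of $\lambda$ is
a hyperplane section which meets the boundary transversally in general points. So if
$\partial\beta=0$, then $\lambda\beta$ vanishes on the boundary and comes from $H^{20}_c(X)$.
With $\gamma_0$ and $\eta$ as in Lemma \ref{lem-div} we have $\lambda\eta=0$, and therefore
$$
\latt{\lambda(\gamma-\gamma_0),\lambda\beta}=
\latt{\lambda(\gamma-\gamma_0)-\eta,\lambda\beta}=0 .
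$$
The pairing $\latt{\lambda\,\cdot\,,\lambda\,\cdot\,}$ on $\IH^{18}$ is non-degenerate. It follows
that $H^{18}(X)/S^9$ is a quotient of the dual of the image of $\partial$. This is compatible with
Hecke operators and, up to a Tate twist, with Hodge structures.

Let $P$ be the stabiliser of an isotropic plane $E$. Its Levi factor is $\GL(E)\times G'$, with
$G'$ as in Proposition \ref{pr-def}. Let $\mathfrak n$ be its nilradical. The image of $\partial$
consists of locally constant sections of $H^{18}(\mathfrak n)^{\SL(E)}$. By Kostant's theorem
this space is a quotient of the $\SL(E)$-invariants in $\Lambda^{18}(E\otimes E^\perp/E)^\vee$, and
its highest weights for $G'$ are $(2,\dots,2,\pm2)$. In particular it has Hodge type $(9,9)$, and so
has $H^{18}(X)$. As a Hecke module, the image of $\partial$ is contained in a sum of
representations unitarily induced from $(\chi\circ\det)|\det|^{-1/2}\otimes\pi'_f$. Here $\chi$ is
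a Dirichlet character and $\pi'$ is automorphic on $G'$ with one of these highest weights.

We determine the levels of $\chi$ and $\pi'$. Let $E_p\subset L\otimes\ZZ_p$ be any primitive
isotropic sublattice of rank $2$. A non-cyclic isotropic $p$-subgroup of $B^\vee/B$ would contain
$p^{-1}B/B$, and then $p^2$ would divide $c(B)$. So $E_p$ contains a vector $u$ with
$(u,L\otimes\ZZ_p)=\ZZ_p$. Then $u$ lies in a hyperbolic plane, whose complement is
$(9U\oplus B(-1))\otimes\ZZ_p$. The torus of this hyperbolic plane stabilises $E_p$, acts on it with
any unit determinant, and acts trivially on $E_p^\perp/E_p$. Hence $\chi$ is unramified everywhere,
that is, $\chi=1$. Next choose a second basis vector of $E_p$ in the complement. Its component in $9U$
can be moved into one copy of $U$. So $E_p$ is orthogonal to a copy of
$8U\otimes\ZZ_p\cong2E_8(-1)\otimes\ZZ_p$. Hence $\pi'$ satisfies the hypotheses of
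Proposition \ref{pr-def}.

Suppose that a discrete representation $\pi$ gives a non-special class in $H^{18}(X)$. The Hodge type
of a class agrees with that of its harmonic form \cite{HZ}. So $\pi_\infty=A_r(0)$ with $r\le9$, and
$r=9$ by the cases already proved. The Hecke eigenvalues of $\pi$ occur in $H^{18}(X)/S^9$. Therefore
$$
L^\Sigma(s,\pi)=\zeta^\Sigma(s-1)\,\zeta^\Sigma(s)^2\,\zeta^\Sigma(s+1)\,L^\Sigma(s,\pi')
$$
for some $\pi'$ as above. By Proposition \ref{pr-def} this function has a pole at $s=2$. This
contradicts Theorem \ref{thm-crit}.
\end{proof}

\section{New cases of the Hodge conjecture for moduli spaces}

{\bf 5.1 Toroidal compactifications.}

\begin{theorem}\label{thm-tor}
Let $L$, $\Gamma$ and $r$ be as in Theorem \ref{thm-main}. Let $\overline\cF$ be a projective toroidal
compactification of $\cF_L(\Gamma)$ with finite quotient singularities. Then $H^{r,r}(\overline\cF)$ is
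spanned by algebraic cycles. In particular $\overline\cF$ satisfies the Hodge conjecture in codimension
$r$, and also the Tate conjecture over any number field of definition.
\end{theorem}

\begin{proof}
The lowest weight part of Borel--Moore homology is right exact for the decomposition into a closed
subset and its complement. It is surjective under proper surjective maps. So it suffices to show that
the classes of type $(p,p)$ in the relevant pure cohomology group of each stratum, or of a finite cover
of it, are algebraic. For the open stratum this is Theorem \ref{thm-main}. The other strata are covered
by tori and by fibre powers of universal elliptic curves. The pure cohomology of a torus is $H^0$. That
of a fibre power consists of $\SL_2$-invariants, which are polynomials in divisor classes, and of Tate
twists of parabolic cohomology groups. The latter have no part of type $(p,p)$.

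By the Hodge--Tate decomposition, the Galois invariants in $H^{2r}(\overline\cF,\QQ_\ell(r))$ have
dimension at most $h^{r,r}$ over every number field. So they lie in the span of the algebraic classes.
\end{proof}

\noindent{\bf 5.2 Polarised symplectic manifolds.}

\begin{theorem}\label{thm-hk}
Let $\mathcal M$ be a component of a moduli space of polarised irreducible symplectic manifolds. Then
$H^{2r}_\pure(\mathcal M)$ consists of special classes in the following cases:
\begin{enumerate}
\item type $\Kthree^{[m]}$ and $r\neq9,10$;
\item type $\Kthree^{[m]}$ with $m-1$ squarefree, and $r\neq10$;
\item O'Grady's ten-dimensional type and $r\neq10,11$.
\end{enumerate}
In these codimensions the Hodge and Tate conjectures hold for the compactifications of the period space
considered in Theorem \ref{thm-tor}.
\end{theorem}

\begin{proof}
By the Torelli theorem and the description of the monodromy groups \cite{Mar,On}, $\mathcal M$ is Zariski
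open in $\cF_L(\Gamma)$. Here $L$ is the orthogonal complement of the polarisation $h$, and
$\Gamma\supset\tSO(L)$. Restriction to an open subset is surjective on pure cohomology. The Beauville
lattice is $II_{2,18}\oplus R$ with $R=U\oplus\latt{2-2m}$ or $R=U\oplus A_2(-1)$. By Eichler's criterion
we may assume $h\in R$, as in \cite{GHS2}. So $L=II_{2,18}\oplus B(-1)$, where $B(-1)$ is primitive of
corank $1$ in $R$. Extend a basis of it to a basis of $R$ and expand the Gram determinant. This shows that
$c(B)$ divides $m-1$ in the first case, and that $c(B)^2$ divides $3$ in the second. Now apply Theorems
\ref{thm-main} and \ref{thm-tor} with $n=20$ and $n=21$.
\end{proof}

\noindent{\bf 5.3 Pointed $\Kthree$ surfaces.}
\smallskip

Let $\cF_{2d,N}$ be the moduli space of $\Kthree$ surfaces with a primitive ample class of degree $2d$ and
$N$ ordered points, which may coincide. It has dimension $19+2N$. Over a Noether--Lefschetz locus consider
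the polynomials in $\lambda$, the diagonals, and the divisor classes of the polarising lattice on the $N$
factors. We call the combinations of their push-forwards {\it tautological}. Special cycles with
coefficients were first applied to such families by Bergeron and Li \cite{BL}.

\begin{theorem}\label{thm-pt}
If $r\le12$ or $r\ge2N+7$, then $H^{2r}_\pure(\cF_{2d,N})$ consists of tautological classes. In particular,
for $N\le3$ and all $d$, the Hodge conjecture holds for $\cF_{2d,N}$ in every codimension.
\end{theorem}

\begin{proof}
After adding a level structure, the projection $f$ to the moduli space of surfaces is smooth and projective.
Its Leray spectral sequence degenerates and is compatible with weights. The sheaf $R^qf_*\CC$ vanishes for
odd $q$. For even $q$ it is a sum of local systems $V^{\otimes l}$ with $2l\le\min(q,4N-q)$. If $k+q=2r$,
our hypothesis gives $k'+2l\le24$, where $k'=\min(k,38-k)$.

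The constituents $V_\xi$ of $V^{\otimes l}$ have $|\xi|\le l$. By Theorem \ref{thm-19} the pure part of
$H^k(\cF_{2d,0},V^{\otimes l})$ is spanned by classes $\lambda^j[Z_M\otimes x]$ with $\dim M\le12-l$. Then
$l<\dim M^\perp$. By classical invariant theory, the $\SO(M^\perp)$-invariant tensor $x$ is built from vectors
of $M$ and the quadratic form. On the fibres over $Z_M$ these are given by divisor classes and diagonals. So
$\lambda^j[Z_M\otimes x]$ is the leading term of a tautological class for the Leray filtration. We conclude by
induction along this filtration.
\end{proof}

\noindent{\bf Remark 1.}
For $d=1$ all blocks have level one, and (\ref{eq-sign}) allows one to list the parameters. The resulting
dimensions of $H^{2r}_\pure$ for the quasi-polarised moduli space and $r=0,\dots,9$ are
$1,2,3,5,6,8,10,12,13,14$. They agree with the numbers obtained geometrically in \cite{COP}.
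\smallskip

\noindent{\bf Remark 2.}
Theorem \ref{thm-main} says nothing about the codimensions $10\le r\le n-10$. The condition on $c(B)$ was used
only to bound the level of the boundary data $\chi$ and $\pi'$ in \S 4. We do not know whether it is necessary.

\begin{thebibliography}{AGIKMS}
\small

\bibitem[Ar]{Ar} J.~Arthur, {\it The endoscopic classification of representations.} AMS Colloq. Publ. 61, 2013.

\bibitem[At]{At} H.~Atobe, {\it The set of local A-packets which contain a given representation.} arXiv:2201.00952.

\bibitem[AGIKMS]{AGIKMS} H.~Atobe, W.~T.~Gan, A.~Ichino, T.~Kaletha, A.~M\'{\i}nguez, S.~W.~Shin, {\it Local intertwining relations and co-tempered A-parameters of classical groups.} arXiv:2410.13504.

\bibitem[BL]{BL} N.~Bergeron, Z.~Li, {\it Tautological classes on moduli spaces of hyper-K\"ahler manifolds.} Duke Math. J. 168 (2019).

\bibitem[BLMM]{BLMM} N.~Bergeron, Z.~Li, J.~Millson, C.~M{\oe}glin, {\it The Noether--Lefschetz conjecture and generalizations.} Invent. Math. 208 (2017).

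\bibitem[BMM]{BMM} N.~Bergeron, J.~Millson, C.~M{\oe}glin, {\it Hodge type theorems for arithmetic manifolds associated to orthogonal groups.} IMRN (2017).

\bibitem[BZ]{BZ} I.~Bernstein, A.~Zelevinsky, {\it Induced representations of reductive $p$-adic groups I.} Ann. Sci. ENS 10 (1977).

\bibitem[BC]{BC} A.~Borel, W.~Casselman, {\it $L^2$-cohomology of locally symmetric manifolds of finite volume.} Duke Math. J. 50 (1983).

\bibitem[BM]{BM} J.~H.~Bruinier, M.~M\"oller, {\it Cones of Heegner divisors.} J. Algebraic Geom. 28 (2019).

\bibitem[BrZ]{BrZ} J.~H.~Bruinier, R.~Zuffetti, {\it Lefschetz decompositions of Kudla--Millson theta functions.} Proc. Lond. Math. Soc. 133 (2026).

\bibitem[COP]{COP} S.~Canning, D.~Oprea, R.~Pandharipande, {\it The Chow ring of the moduli space of degree $2$ quasi-polarized K3 surfaces.} Preprint, 2023.

\bibitem[Ca]{Ca} A.~Caraiani, {\it Local-global compatibility and the action of monodromy on nearby cycles.} Duke Math. J. 161 (2012).

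\bibitem[CS]{CS} W.~Casselman, F.~Shahidi, {\it On irreducibility of standard modules for generic representations.} Ann. Sci. ENS 31 (1998).

\bibitem[CL]{CL} G.~Chenevier, J.~Lannes, {\it Automorphic forms and even unimodular lattices.} Springer, 2019.

\bibitem[CU]{CU} L.~Clozel, E.~Ullmo, {\it \'Equidistribution de sous-vari\'et\'es sp\'eciales.} Ann. of Math. 161 (2005).

\bibitem[FM]{FM} J.~Funke, J.~Millson, {\it Cycles with local coefficients for orthogonal groups and vector-valued Siegel modular forms.} Amer. J. Math. 128 (2006).

\bibitem[GQT]{GQT} W.~T.~Gan, Y.~Qiu, S.~Takeda, {\it The regularized Siegel--Weil formula (the second term identity) and the Rallis inner product formula.} Invent. Math. 198 (2014).

\bibitem[GH]{GH} V.~Gritsenko, K.~Hulek, {\it Uniruledness of orthogonal modular varieties.} J. Algebraic Geom. 23 (2014).

\bibitem[GHS1]{GHS1} V.~Gritsenko, K.~Hulek, G.~K.~Sankaran, {\it The Kodaira dimension of the moduli of K3 surfaces.} Invent. Math. 169 (2007).

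\bibitem[GHS2]{GHS2} V.~Gritsenko, K.~Hulek, G.~K.~Sankaran, {\it Moduli spaces of irreducible symplectic manifolds.} Compos. Math. 146 (2010).

\bibitem[HD]{HD} C.~Halleck-Dub\'e, {\it The weighted fundamental lemma for non-split groups.} arXiv:2611.26750.

\bibitem[HZ]{HZ} M.~Harris, S.~Zucker, {\it Boundary cohomology of Shimura varieties III.} M\'em. SMF 85 (2001).

\bibitem[HM]{HM} S.~Horinaga, S.~Ma, {\it Holomorphic differential forms on some orthogonal modular varieties.} arXiv:2606.31395.

\bibitem[Ho]{Ho} R.~Howe, {\it Transcending classical invariant theory.} J. Amer. Math. Soc. 2 (1989).

\bibitem[HKK]{HKK} J.~S.~Hsia, Y.~Kitaoka, M.~Kneser, {\it Representations of positive definite quadratic forms.} J. reine angew. Math. 301 (1978).

\bibitem[JS1]{JS1} D.~Jiang, D.~Soudry, {\it The local converse theorem for $\SO(2n+1)$ and applications.} Ann. of Math. 157 (2003).

\bibitem[JS2]{JS2} D.~Jiang, D.~Soudry, {\it On the genericity of cuspidal automorphic forms of $\SO(2n+1)$, II.} Compos. Math. 143 (2007).

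\bibitem[KM]{KM} S.~Kudla, J.~Millson, {\it Intersection numbers of cycles on locally symmetric spaces and Fourier coefficients of holomorphic modular forms in several complex variables.} Publ. Math. IH\'ES 71 (1990).

\bibitem[KR]{KR} S.~Kudla, S.~Rallis, {\it A regularized Siegel--Weil formula: the first term identity.} Ann. of Math. 140 (1994).

\bibitem[LR]{LR} E.~Lapid, S.~Rallis, {\it On the local factors of representations of classical groups.} In: Automorphic representations, $L$-functions and applications, de Gruyter, 2005.

\bibitem[Lo]{Lo} E.~Looijenga, {\it $L^2$-cohomology of locally symmetric varieties.} Compos. Math. 67 (1988).

\bibitem[Mar]{Mar} E.~Markman, {\it A survey of Torelli and monodromy results for holomorphic-symplectic varieties.} In: Complex and differential geometry, Springer, 2011.

\bibitem[Mo]{Mo} C.~M{\oe}glin, {\it Non nullit\'e de certains rel\`evements par s\'eries th\^eta.} J. Lie Theory 7 (1997).

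\bibitem[MW]{MW} C.~M{\oe}glin, J.-L.~Waldspurger, {\it Spectral decomposition and Eisenstein series.} Cambridge Univ. Press, 1995.

\bibitem[MS]{MS} S.~Mozes, N.~Shah, {\it On the space of ergodic invariant measures of unipotent flows.} Ergodic Theory Dynam. Systems 15 (1995).

\bibitem[On]{On} C.~Onorati, {\it On the monodromy group of desingularised moduli spaces of sheaves on K3 surfaces.} J. Algebraic Geom. 31 (2022).

\bibitem[PS]{PS} C.~Peters, M.~Saito, {\it Lowest weights in cohomology of variations of Hodge structure.} Nagoya Math. J. 206 (2012).

\bibitem[PSR]{PSR} I.~Piatetski-Shapiro, S.~Rallis, {\it $L$-functions for the classical groups.} In: Lecture Notes in Math. 1254, 1987.

\bibitem[Ra]{Ra} S.~Rallis, {\it On the Howe duality conjecture.} Compos. Math. 51 (1984).

\bibitem[Ri]{Ri} K.~Ribet, {\it On $l$-adic representations attached to modular forms.} Invent. Math. 28 (1975).

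\bibitem[RS]{RS} B.~Roberts, R.~Schmidt, {\it Local newforms for $\mathrm{GSp}(4)$.} Lecture Notes in Math. 1918, 2007.

\bibitem[SS]{SS} L.~Saper, M.~Stern, {\it $L_2$-cohomology of arithmetic varieties.} Ann. of Math. 132 (1990).

\bibitem[Sch]{Sch} R.~Schmidt, {\it Paramodular forms in CAP representations of $\mathrm{GSp}(4)$.} Acta Arith. 194 (2020).

\bibitem[Ta]{Ta} O.~Ta\"{\i}bi, {\it Arthur's multiplicity formula for certain inner forms of special orthogonal and symplectic groups.} J. Eur. Math. Soc. 21 (2019).

\bibitem[VZ]{VZ} D.~Vogan, G.~Zuckerman, {\it Unitary representations with non-zero cohomology.} Compos. Math. 53 (1984).

\bibitem[Xu]{Xu} B.~Xu, {\it On M{\oe}glin's parametrization of Arthur packets for $p$-adic quasisplit $\Sp(N)$ and $\SO(N)$.} Canad. J. Math. 69 (2017).

\bibitem[Zu]{Zu} R.~Zuffetti, {\it Cones of orthogonal Shimura subvarieties and equidistribution.} Manuscripta Math. (2024).

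\end{thebibliography}

\end{document}
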